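# The bi-Lipschitz decomposition conjecture is false in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ and every $L\ge1$ we construct an orientation-preserving bi-Lipschitz homeomorphism of $\mathbb R^n$, and of $S^n$, that is not a finite composition of $L$-bi-Lipschitz maps. The map is differentiable everywhere and smooth away from one point. The obstruction is local, so the result holds on every Riemannian manifold of dimension at least four.

## 1. Introduction

A map is *$L$-bi-Lipschitz* if it changes all distances by a factor between $1/L$ and $L$. The *decomposition conjecture*, also called the factorization problem, asserts that for every $\varepsilon>0$, every orientation-preserving bi-Lipschitz homeomorphism of $S^n$ or $\mathbb R^n$ is a finite composition of $(1+\varepsilon)$-bi-Lipschitz homeomorphisms. See [FM, Conjecture 1.1], [FV, Conjecture 1.1] and [DRS]. It is elementary for $n=1$. To my knowledge it was open for every $n\ge2$.

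The best previous results are as follows.

- Freedman and He [FH] studied the factorization of the logarithmic spiral map. Sharp bounds on the number of factors are in [GM] and [AIPS].
- Fletcher and Markovic [FM] proved the conjecture for $C^1$ diffeomorphisms of $S^n$.
- Fletcher and Vellis [FV] proved it for planar multitwists around Cantor sets of Assouad dimension less than one.
- David, Romney and Schul [DRS] factored every bi-Lipschitz homeomorphism of $S^n$ outside a set of small measure, with a uniform bound on the number of factors. They left open whether the exceptional set is needed.
- In the negative direction, McMillan [M] found quasiconformal homeomorphisms of certain closed manifolds, such as $S^3\times S^{n-3}$ with $n\ge5$, that are not compositions of nearly conformal maps. His obstruction is global and does not apply to $S^n$ or $\mathbb R^n$.

We show that the conjecture fails for $n\ge4$, even if $1+\varepsilon$ is replaced by an arbitrarily large constant. In the two theorems below, an *embedding* is an embedding of an open subset of $\mathbb R^n$ into $\mathbb R^n$, of either orientation.

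**Theorem 1.** *Let $n\ge4$ and $K\ge1$. There is a bi-Lipschitz homeomorphism $f$ of $\mathbb R^n$ with the following properties.*

*(a) It preserves volume, fixes $0$, and is the identity outside the unit ball. It is a $C^\infty$ diffeomorphism of $\mathbb R^n\setminus\{0\}$, and it is differentiable at $0$ with $Df(0)=I$.*

*(b) On no neighbourhood of $0$ is $f$ a finite composition of embeddings that are bi-Lipschitz and $K$-quasiconformal.*

*In particular, for $K=L^{2n}$, the map $f$ is not a finite composition of $L$-bi-Lipschitz maps.*

Thus the Fletcher–Markovic theorem fails once the derivative may be discontinuous at a single point. It also has no uniform version for smooth maps.

**Theorem 2.** *Let $n\ge4$ and $L\ge1$. There is a constant $M$ such that for every $m$, some $M$-bi-Lipschitz $C^\infty$ diffeomorphism of $\mathbb R^n$ is not a composition of $m$ or fewer $L$-bi-Lipschitz embeddings on the unit ball. It can be chosen volume preserving, supported in the unit ball, and smoothly isotopic to the identity.*

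**Corollary 3.** *Let $\mathcal M$ be a connected Riemannian manifold of dimension $n\ge4$, or $S^n$ with the chordal metric. For every $L$, some bi-Lipschitz homeomorphism of $\mathcal M$ supported in a small ball lies outside the group generated by the $L$-bi-Lipschitz homeomorphisms. That group has index at least $2^{\aleph_0}$ in the group of all bi-Lipschitz homeomorphisms.*

The cases $n=2,3$ remain open. So does Gehring's quasiconformal factorization problem on $S^n$, $n\ge3$, where the factors need not be bi-Lipschitz.

**Outline.** Write $\mathbb R^n=\mathbb R^3\times\mathbb R^k$. We use a periodic diffeomorphism $\Phi$ supported over $N\setminus\{p\}$, where $N\subset\mathbb R^3$ is a knotted solid torus and $p\in N$.

1. We combine infinitely many thin copies of $\Phi$ with disjoint supports. Any factorization of the resulting map has a blow-up that is a *straight* factorization of $\Phi$. This means that every partial composition sends the planes $\{x\}\times\mathbb R^k$, for $x=p$ and for $x\notin N$, affinely to parallel planes (§6).
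2. Comparing a factor with its translates gives an isotopy that fixes these planes. In the universal cover of $N\times\mathbb R^k$, tie a rope from one lift of $\{p\}\times\mathbb R^k$ to the boundary, and count how often the isotopy swings it around the next lift. The count is additive up to bounded error. If $N$ is knotted enough, it is bounded for each factor, however much the earlier factors have deformed $N$ (§§3–4).
3. For $\Phi$ the count grows linearly (§5).

The map $\Phi$ is modelled on the barbell diffeomorphisms of Budney and Gabai [BG]. The count is an asymptotic relative of the Dax invariant; see [Ko]. The near-maximization in §6 is in the spirit of Burago and Kleiner [BuK], and Lemma 4 is a quantitative form of a theorem of Brown and Kister [BrK]. No results from these four papers are assumed.

## 2. Conventions

Fix $n=3+k$ with $k\ge1$. Points of $\mathbb R^n$ are written $(x,y)\in\mathbb R^3\times\mathbb R^k$, and $\pi(x,y)=x$. The *vertical plane over $x$* is $\{x\}\times\mathbb R^k$. Let $e_1$ be the first basis vector of $\mathbb R^k$, and put $\tau_s(x,y)=(x,y+se_1)$.

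Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $h$ is *$\eta$-quasisymmetric* if, for distinct $a,b,c$,
$$\frac{|h(a)-h(b)|}{|h(a)-h(c)|}\le\eta\Big(\frac{|a-b|}{|a-c|}\Big).$$
An $L$-bi-Lipschitz map satisfies this with $\eta(t)=L^2t$. We use three standard facts [He, Chapters 10–11].

- Inverses and compositions of quasisymmetric maps are quasisymmetric, quantitatively.
- The $\eta$-quasisymmetric homeomorphisms of $\mathbb R^n$ fixing two given points form a compact family under locally uniform convergence.
- A $K$-quasiconformal embedding is $\eta$-quasisymmetric near each point, with $\eta$ depending only on $n$ and $K$.

Fix an arbitrary $\eta$ until §7. Choose $\eta'$ such that $h\circ\tau\circ h^{-1}$ is $\eta'$-quasisymmetric whenever $h$ is an $\eta$-quasisymmetric homeomorphism of $\mathbb R^n$ and $\tau$ is a translation.

## 3. A knotted solid torus

**Lemma 4.** *There is an integer $R=R(n,\eta')$ with the following property. Let $O\subset\mathbb R^3$ be bounded and open. Let $G$ be an $\eta'$-quasisymmetric homeomorphism of $\mathbb R^n$ that is the identity outside $O\times\mathbb R^k$. Then each $x\in O$ is joined to $\pi G(x,0)$ by a polygonal path in $O$ with at most $R$ edges.*

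*Proof.* Suppose that $(O_j,G_j,x_j)$ is a counterexample for $R=j$, and put $Z_j=\mathbb R^3\setminus O_j$. After conjugating by similarities, we may assume that $x_j=0$ and that a fixed unit vector $z_0$ is a point of $Z_j$ nearest to $0$.

Every $G_j$ fixes the vertical plane over $z_0$ pointwise. Along a subsequence, therefore, $G_j\to G$ and $\operatorname{dist}(\cdot,Z_j)\to\operatorname{dist}(\cdot,Z_\infty)$ locally uniformly, where $G$ is a homeomorphism and $Z_\infty$ is a closed set not containing $0$. The map $G$ fixes $Z_\infty\times\mathbb R^k$ pointwise. It preserves orientation, since each $G_j$ is the identity on a nonempty open set.

Let $V$ be the component of $\mathbb R^3\setminus Z_\infty$ containing $0$, and put $\hat V=V\times\mathbb R^k$. Then $G(\hat V)$ is equal to $\hat V$ or disjoint from it. In the second case, consider the map equal to $G$ on $\hat V$ and to the identity elsewhere. It is continuous and proper. It omits $\hat V$, so its degree is $0$. It covers $G(\hat V)$ twice with positive orientation, so its degree is $2$. This is impossible.

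Hence a polygonal path in $V$ joins $0$ to $\pi G(0,0)$. For large $j$ this path, extended by one short edge to $\pi G_j(0,0)$, lies in $O_j$. This is a contradiction. ∎

Fix this $R$ and an integer $\nu>2R^2$. Let $N$ be an open tubular neighbourhood of a smooth connected sum of $\nu$ trefoil knots, with $\bar N$ in the open unit ball of $\mathbb R^3$. Put
$$T=\{(w,\theta)\in\mathbb R^2\times\mathbb R:|w|\le1\},\qquad e=(0,0,1).$$
We choose $N$ so that there is a smooth covering $\kappa:T\to\bar N$ with constant nonzero Jacobian, whose deck group is generated by translation by $e$. To arrange this, take tubular coordinates with Jacobian $J$, replace $w_1$ by $\int_0^{w_1}J(t,w_2,\theta)\,dt$, restrict to a thin cylinder, and rescale $w$.

**Lemma 5.** *Let $H$ be a homeomorphism of $\mathbb R^n$ that maps each vertical plane over $\mathbb R^3\setminus N$ onto a vertical plane. Write $H(N\times\mathbb R^k)=N'\times\mathbb R^k$. Then every closed polygonal path in $N'$ with at most $2R$ edges is null-homotopic in $N'$.*

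*Proof.* The set $N'$ is open, and $h(x)=\pi H(x,0)$ is a homeomorphism from $\mathbb R^3\setminus N$ onto $\mathbb R^3\setminus N'$. Let $U=\mathbb R^3\setminus\bar N$, and let $N^+$ be a slightly larger open tubular neighbourhood. The open sets
$$h(U)\qquad\text{and}\qquad V=N'\cup h(N^+\setminus N)$$
cover $\mathbb R^3$. Their intersection $h(N^+\setminus\bar N)$ is homotopy equivalent to a torus.

Suppose that $\Gamma$ is an essential closed polygon in $N'$ with at most $2R$ edges. After a small perturbation of its vertices, it is a knot with a diagram having fewer than $2R^2$ crossings. By the Wirtinger presentation, its group has at most $2R^2$ generators. So for every rank-one complex local system $\mathcal L$,
$$\dim H^1(\mathbb R^3\setminus\Gamma;\mathcal L)\le2R^2.\tag{1}$$

Let $\mu\subset N^+\setminus\bar N$ be a meridian circle. The loop $H^{-1}(\Gamma\times\{0\})$ is essential in $N\times\mathbb R^k$, so it is nonzero in $H_1((\mathbb R^3\setminus\mu)\times\mathbb R^k)$. Applying $H$ shows that $\Gamma$ is nonzero in $H_1(\mathbb R^3\setminus h(\mu))$. By Alexander duality, the linking number $q=\operatorname{lk}(h(\mu),\Gamma)$ is nonzero.

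Let $\zeta=e^{i\pi/3}$ and choose $\xi$ with $\xi^q=\zeta$. Let $\mathcal L$ have monodromy $\xi^{\operatorname{lk}(\cdot,\Gamma)}$. Its monodromy along $h(\mu)$ is $\zeta\neq1$. A nontrivial rank-one local system on a torus has zero cohomology. The Mayer–Vietoris sequence for $h(U)$ and $V\setminus\Gamma$ therefore gives a surjection
$$H^1(\mathbb R^3\setminus\Gamma;\mathcal L)\longrightarrow H^1(h(U);\mathcal L)\cong H^1(U;\mathbb C_\zeta),$$
where meridians act on $\mathbb C_\zeta$ by $\zeta$.

The group $\pi_1U$ has meridian generators $a,b_1,\dots,b_\nu$ and relations $ab_ia=b_iab_i$. For a cocycle $c$ these relations read
$$(1-\zeta+\zeta^2)\big(c(a)-c(b_i)\big)=0,$$
and they hold automatically. The cocycles thus have dimension $\nu+1$, and the coboundaries have dimension $1$. Hence $\dim H^1(U;\mathbb C_\zeta)=\nu>2R^2$, contradicting (1). ∎

## 4. Flux

Put
$$p_0=-e/2,\qquad p_1=e/2,\qquad p=\kappa(p_0)=\kappa(p_1),\qquad Z=(\mathbb R^3\setminus N)\cup\{p\}.$$
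The convex set $\tilde X=T\times\mathbb R^k\subset\mathbb R^n$ is the universal cover of $X=\bar N\times\mathbb R^k$. Let $P_i=\{p_i\}\times\mathbb R^k$.

Let $\omega$ be the pullback of the standard area form of total mass one on $S^2$ under $(x,y)\mapsto(x-p_1)/|x-p_1|$. It is a smooth closed $2$-form on $\mathbb R^n\setminus P_1$, bounded on each set at positive distance from $P_1$. We will apply Stokes' theorem to Lipschitz maps of polyhedra, which is justified by smoothing the maps.

A *motion* is a family $g=(g_s)_{s\ge0}$ of homeomorphisms of $\mathbb R^n$ such that:

- $g_0=\mathrm{id}$, and every $g_s$ fixes $Z\times\mathbb R^k$ pointwise;
- the $g_s$ have a common bi-Lipschitz constant, and $(s,z)\mapsto g_s(z)$ is Lipschitz.

The product $gg'=(g_s\circ g'_s)$ of two motions is a motion.

A motion lifts to an isotopy $\tilde g_s$ of $\tilde X$ with $\tilde g_0=\mathrm{id}$, which fixes $\partial\tilde X$, $P_0$ and $P_1$ pointwise. The covering changes lengths by bounded factors and $\tilde X$ is convex. So the $\tilde g_s$ are uniformly bi-Lipschitz, and $(s,z)\mapsto\tilde g_s(z)$ is Lipschitz. In particular, the $\tilde g_s$ change distances to $P_1$ by bounded factors.

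A *rope* is a Lipschitz path $\gamma:[0,1]\to\tilde X\setminus P_1$ with $\gamma(0)\in P_0$ and $\gamma(1)\in\partial\tilde X$. Define the *flux*
$$\operatorname{Fl}_t(g,\gamma)=\int_{[0,t]\times[0,1]}\Sigma^*\omega,\qquad\Sigma(s,u)=\tilde g_s(\gamma(u)).$$
We say that $g$ has *bounded flux* if $\sup_t|\operatorname{Fl}_t(g,\gamma)|<\infty$.

**Lemma 6.** *Having bounded flux does not depend on the rope. If $g$ and $g'$ have bounded flux, so does $gg'$.*

*Proof.* The sets $P_0$ and $\partial\tilde X$ are connected, and $\tilde X\setminus P_1\simeq S^2$ is simply connected. So any two ropes $\gamma,\gamma'$ are joined by a Lipschitz homotopy $\Delta(v,u)$ through ropes. Apply Stokes' theorem to $(s,v,u)\mapsto\tilde g_s\Delta(v,u)$. The faces $u=0,1$ contribute nothing, because there the map does not depend on $s$. Hence
$$|\operatorname{Fl}_t(g,\gamma')-\operatorname{Fl}_t(g,\gamma)|\le\Big|\int\Delta^*\omega\Big|+\Big|\int(\tilde g_t\Delta)^*\omega\Big|.\tag{2}$$
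The right side is bounded independently of $t$, in terms of $g$, the Lipschitz constant of $\Delta$, and the distance of its image from $P_1$. This proves the first assertion.

Next apply Stokes' theorem to $\tilde g_s\tilde g'_{s'}\gamma(u)$ on the prism $\{0\le s\le s'\le t\}\times[0,1]$. It gives
$$\operatorname{Fl}_t(gg',\gamma)=\operatorname{Fl}_t(g',\gamma)+\operatorname{Fl}_t(g,\tilde g'_t\gamma).$$
The ropes $\tilde g'_t\gamma$, $t\ge0$, have common endpoints and a common Lipschitz constant. They stay at some distance $\delta>0$ from $P_1$. By Arzelà–Ascoli there are finitely many of them such that every other one is uniformly within $\delta/2$ of one of these. Applying (2) to the straight-line homotopies shows that $\operatorname{Fl}_t(g,\tilde g'_t\gamma)$ is bounded in $t$. ∎

Call a bi-Lipschitz homeomorphism $H$ of $\mathbb R^n$ *straight* if there is a linear map $A:\mathbb R^k\to\mathbb R^n$ such that
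$$H(x,y)=H(x,0)+Ay\qquad(x\in Z,\ y\in\mathbb R^k).\tag{3}$$
The essential feature of the next proposition is that the bi-Lipschitz constant of $H$ is arbitrary.

**Proposition 7.** *Let $g$ be a motion and let $H$ be straight. If all the maps $Hg_sH^{-1}$ are $\eta'$-quasisymmetric, then $g$ has bounded flux.*

*Proof.* The map $A$ is injective. After composing $H$ with an orthogonal map, we may assume that $A\mathbb R^k=\{0\}\times\mathbb R^k$. Then $H$ maps each vertical plane over $Z$ onto a vertical plane. Write
$$H(N\times\mathbb R^k)=N'\times\mathbb R^k,\qquad H(\{p\}\times\mathbb R^k)=\{p'\}\times\mathbb R^k.$$
The open set $N'$ is bounded, since $H$ is Lipschitz and $N\times\mathbb R^k$ lies within bounded distance of the plane over $p$.

Let $b'$ be a point of $\mathbb R^3\setminus N'$ nearest to $p'$, and put $\iota(u)=p'+u(b'-p')$. Then $\iota([0,1))\subset N'$. The map
$$\sigma(u,y)=H^{-1}(\iota(u),y)$$
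is a proper bi-Lipschitz embedding of $[0,1]\times\mathbb R^k$ into $X$. For $i=0,1$, let $\sigma_i$ be its lift to $\tilde X$ with $\sigma_i(\{0\}\times\mathbb R^k)=P_i$. The $\sigma_i$ are proper embeddings, and their images $W_0,W_1$ are disjoint. We use the rope $\gamma(u)=\sigma_0(u,0)$.

*Step 1: $\omega$ is exact on a neighbourhood of $\tilde X\setminus W_1$.*

The set $W_1$ meets $\partial\tilde X$ exactly in $\sigma_1(\{1\}\times\mathbb R^k)$, which is the vertical plane over a point $b_1\in\partial T$. Let $\rho$ be the outward normal ray to $T$ at $b_1$. Then $W^+=W_1\cup(\rho\times\mathbb R^k)$ is closed in $\mathbb R^n$ and homeomorphic to $[0,\infty)\times\mathbb R^k$.

So $W^+\cup\{\infty\}$ is a topologically embedded closed disc in $S^n$. The complement of any such disc has zero reduced homology [Ha, Proposition 2B.1]. By de Rham's theorem, $\omega=d\alpha$ for a smooth $1$-form $\alpha$ on $\mathbb R^n\setminus W^+$.

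*Step 2: the ropes $\tilde g_s\gamma$ stay in a compact subset of $\tilde X\setminus W_1$.*

These ropes have fixed endpoints and bounded length. If the claim fails, then $\tilde g_{s_j}\gamma(u_j)$ converges to a point of $W_1$ for some $s_j,u_j$. Pass to a subsequence such that $u_j\to u_*$, the maps $g_{s_j}$ converge locally uniformly to a bi-Lipschitz homeomorphism $g_*$, and $\tilde g_{s_j}\gamma\to\gamma_*$ uniformly.

The path $\gamma_*$ lifts $u\mapsto g_*\sigma(u,0)$, starts at $\sigma_0(0,0)$, and satisfies $\gamma_*(u_*)\in W_1$. Since $\gamma_*(1)=\gamma(1)\in W_0$, we have $u_*<1$.

The map $G=Hg_*H^{-1}$ satisfies the hypotheses of Lemma 4 with $O=N'$. Put $\phi(x)=\pi G(x,0)$, so that $\phi(p')=p'$ and $\phi(N')\subset N'$. For $0\le u\le u_*$, form a loop $\ell_u$ in $N'$ based at $p'$ as follows:

- follow $\phi\circ\iota$ from $p'$ to $\phi(\iota(u))$;
- go to $\iota(u)$ by a polygonal path with at most $R$ edges, which exists by Lemma 4;
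- return to $p'$ along $\iota$.

By Lemma 5, the homotopy class of $\ell_u$ does not depend on the polygonal path. The class is locally constant in $u$, because we may move the endpoints of that path slightly while keeping its other vertices fixed. It is trivial for $u=0$. Hence $\ell_{u_*}$ is null-homotopic.

On the other hand, write $\gamma_*(u_*)=\sigma_1(\bar u,\bar y)$. Then $\phi(\iota(u_*))=\iota(\bar u)$, so $\bar u<1$. In $\ell_{u_*}$ we may therefore use the single edge from $\iota(\bar u)$ to $\iota(u_*)$.

Follow $\gamma_*$ up to time $u_*$, and then follow the $\sigma_1$-image of the segment from $(\bar u,\bar y)$ to $(0,0)$. This path lies in the interior of $\tilde X$ and joins two different lifts of $\sigma(0,0)$. So it projects to an essential loop in $N\times\mathbb R^k$. The homotopy equivalence $\pi H:N\times\mathbb R^k\to N'$ sends this loop to one homotopic to $\ell_{u_*}$. This is a contradiction.

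*Step 3: conclusion.* By Steps 1 and 2 and Stokes' theorem,
$$\operatorname{Fl}_t(g,\gamma)=\int_{\tilde g_t\gamma}\alpha-\int_\gamma\alpha.$$
The ropes have bounded length and stay in a compact subset of the domain of $\alpha$, so this is bounded in $t$. ∎

## 5. The model map

**Proposition 8.** *There are a smooth family $\Phi_\lambda$, $0\le\lambda\le1$, of volume-preserving diffeomorphisms of $\mathbb R^n$ and a compact set $E\subset N\setminus\{p\}$ with the following properties.*

*(i) Each $\Phi_\lambda$ is the product of a diffeomorphism in the variables $(x,y_1)$ with the identity in the remaining variables. It commutes with $\tau_3$. It is the identity for $x\notin N$ and for $\operatorname{dist}(y_1,3\mathbb Z)<1/10$.*

*(ii) $\Phi_0=\mathrm{id}$, and $\Phi:=\Phi_1$ is the identity outside $E\times\mathbb R^k$.*

*(iii) The motion $g_s=\tau_{-s}\Phi^{-1}\tau_s\Phi$ does not have bounded flux.*

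*Proof.* The form $\omega$ is pulled back from $\mathbb R^3\setminus\{p_1\}$, so it suffices to treat $k=1$.

*A loop of diffeomorphisms of a ball.* Choose a smooth map $\psi:[0,1]^2\to S^2$ of degree one that equals $e$ near the boundary. Define $Q(s,t)\in SO(3)$ by
$$\partial_tQ=\big((\partial_t\psi)\psi^{\mathsf T}-\psi(\partial_t\psi)^{\mathsf T}\big)Q,\qquad Q(s,0)=I.$$
Then $Q(s,t)e=\psi(s,t)$, and $Q=I$ for $s$ near $0$ or $1$. In particular, $Q(s,1)$ fixes the axis $\mathbb Re$ pointwise.

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,0.8]$ and $\chi=0$ on $[0.9,\infty)$. Define
$$\operatorname{Tw}^{c,r}_{s,\lambda}(x)=c+Q\big(s,\lambda\chi(|x-c|/r)\big)(x-c).$$
This map rotates each sphere about $c$, so it is a volume-preserving diffeomorphism of $\mathbb R^3$. Put
$$\beta_{s,\lambda}=\operatorname{Tw}^{0,1}_{s,\lambda}\circ\big(\operatorname{Tw}^{p_0,1/4}_{s,\lambda}\big)^{-1}\circ\big(\operatorname{Tw}^{p_1,1/4}_{s,\lambda}\big)^{-1}.$$
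We have $\beta_{s,\lambda}(x)=x$ if $\lambda=0$, if $s$ is near $0$ or $1$, or if $|x|\ge0.9$. Moreover, $\beta_{s,1}$ is the identity on each ball $B(p_i,1/5)$, since there the large twist and the twist about $p_i$ both equal $Q(s,1)$.

We claim that
$$\text{the cycle }(s,u)\mapsto\beta_{s,1}(-ue),\quad(s,u)\in[0,1]\times[\tfrac12,1],\quad\text{has }\omega\text{-integral }\pm1.\tag{4}$$
The twist about $p_1$ fixes the points $-ue$. Decrease $\lambda$ to $0$ in the twist about $p_0$ only. This homotopy avoids $p_1$ and is constant on the boundary of the rectangle. It ends at the cycle
$$(s,u)\mapsto-u\,\psi(s,\chi(u)).$$
This cycle misses the segment $[0,p_1]$. Its winding number about $p_1$ therefore equals its winding number about $0$, which is $\pm\deg\psi=\pm1$. This proves (4).

*Placing the loop along a helicoid.* For $l\in\mathbb Z$ and $s\in[l,l+1]$, define a diffeomorphism $\hat\beta_{s,\lambda}$ of $T$ by
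$$\hat\beta_{s,\lambda}(x)=je+\beta_{s-l,\lambda}(x-je)\qquad\text{for }x\in B(je,1),\ \ j\equiv-l\pmod3,$$
and by the identity outside these disjoint balls.

On $T\times\mathbb R$ use the coordinates $(x,s)$, where $x=(w,\theta)$ and $s=y-\theta-1$. This change of coordinates preserves volume. Put
$$\tilde\Psi_\lambda(x,s)=(\hat\beta_{s,\lambda}(x),s).$$
In these coordinates the deck transformation is $(x,s)\mapsto(x+e,s-1)$, and $\tau_3$ is $(x,s)\mapsto(x,s+3)$. The map $\tilde\Psi_\lambda$ commutes with both. So it descends to $\bar N\times\mathbb R$ and extends by the identity to a volume-preserving diffeomorphism $\Psi_\lambda$ of $\mathbb R^4$. Set $\Phi_\lambda=\Psi_\lambda^{-1}$.

A point moved by $\tilde\Psi_\lambda$ has $|\theta-j|\le0.9$ and $s\in[l,l+1]$ for some $j,l$ with $j+l\in3\mathbb Z$. Thus $y\in3\mathbb Z+[0.1,2.9]$, and (i) follows. Property (ii) holds with
$$E=\kappa\Big(\bar B(0,0.9)\setminus\big(B(p_0,\tfrac15)\cup B(p_1,\tfrac15)\big)\Big).$$
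Properties (i) and (ii) imply that $\Phi$ is bi-Lipschitz and that $g$ is a motion.

*The flux.* Let $x(u)$ run along the axis from $p_0$ to $-e$, and then along a radius of the disc $\{\theta=-1\}$ to $\partial T$. Let $\gamma$ be the rope over $x(u)$ in the level set $\{s=0\}$. The map $\tilde\Psi_1$ fixes this level set pointwise, and $\tilde g_s=\tau_{-s}\tilde\Psi_1\tau_s\tilde\Psi_1^{-1}$. Hence
$$\pi\tilde g_s\gamma(u)=\hat\beta_{s,1}(x(u)).$$
This is $3$-periodic in $s$, and it equals $x(u)$ when $s$ is an integer.

For $s\in[0,1]$ only the axial part of the path moves, and it contributes $\pm1$ to the flux by (4). For $s\in[1,3]$, none of the open balls $B(je,1)$ in use meets $\{\theta=0\}$. So the path stays in the half-space $\{\theta<0\}$, where $\omega$ is exact, and the contribution is $0$. Therefore $|\operatorname{Fl}_{3j}(g,\gamma)|=j$ for all $j\ge1$. ∎

**Proposition 9.** *There are no straight homeomorphisms $H_0=\mathrm{id},H_1,\dots,H_m=\Phi$ such that every $H_iH_{i-1}^{-1}$ is $\eta$-quasisymmetric.*

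*Proof.* Suppose there are, with linear maps $A_i$ as in (3). Define
$$\tau^i_s(z)=H_i^{-1}\big(H_i(z)+sA_ie_1\big),\qquad g^i_s=\tau^{i-1}_{-s}\circ\tau^i_s.$$
By (3), each $\tau^i_s$ agrees with $\tau_s$ on $Z\times\mathbb R^k$. So each $g^i$ is a motion.

Put $h_i=H_iH_{i-1}^{-1}$. Then $H_ig^i_sH_i^{-1}=h_i\circ\tau\circ h_i^{-1}\circ\tau'$ for two translations $\tau,\tau'$, and this map is $\eta'$-quasisymmetric. By Proposition 7, each $g^i$ has bounded flux. By Lemma 6, so does
$$g^1_s\cdots g^m_s=\tau^0_{-s}\tau^m_s=\tau_{-s}\Phi^{-1}\tau_s\Phi.$$
This contradicts Proposition 8(iii). ∎

## 6. Forcing the factors to be straight

An *$m$-chain* for a map $f$ on a set $U\subset\mathbb R^n$ is a sequence of embeddings $F_0=\mathrm{id},F_1,\dots,F_m=f$ of $U$ into $\mathbb R^n$ such that each $F_iF_{i-1}^{-1}$ is $\eta$-quasisymmetric and $m$-bi-Lipschitz. The last two conditions are inequalities among the distances $|F_i(a)-F_i(b)|$, so they survive rescaling and pointwise limits. Repeating terms turns an $m$-chain into an $m'$-chain for any $m'\ge m$.

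### The construction

Choose a sequence $c_1,c_2,\dots$ that is dense in $\mathbb R^3\setminus E$, with $|c_l|<l$. Repetitions are allowed. We inductively choose points $a_j\in\mathbb R^3$, numbers $r_j>0$ and finite sets $C_j$, and we write
$$E_j=a_j+r_jE,\qquad U_j=B(a_j,jr_j).$$
The induction maintains $C_j\subset B(0,1)\setminus(E_1\cup\dots\cup E_j)$.

Start with $C_0=\{0\}$ and $r_0=1$. At step $j$, select $d_j\in C_{j-1}$. Choose $a_j$ and $r_j\le10^{-j}r_{j-1}$ so that
$$U_j\subset\big(B(0,1)\cap B(d_j,1/j)\big)\setminus\big(C_{j-1}\cup E_1\cup\dots\cup E_{j-1}\big),$$
and put
$$C_j=C_{j-1}\cup\{a_j+r_jc_l:1\le l\le j\}.$$
Since $E_j\subset U_j$ and the new points lie in $U_j\setminus E_j$, the induction continues. We make the selections so that each point of $C=\bigcup C_j$ equals $d_j$ for infinitely many $j$.

Next we place a copy of $\Phi$ over $E_j$ and cut it off in the $y$ variables. Write $y=(y_1,y')$ and $\|y\|=\max(|y_1|,|y'|)$, and put $\rho_j=1+2^{-j}$. Choose $t_j\in3r_j\mathbb Z\cap(\rho_j,\rho_{j-1})$. Choose a smooth function $\lambda_j(y')\in[0,1]$ with $|\nabla\lambda_j|\le1/r_j$ that equals $1$ for $|y'|\le\rho_j$ and $0$ for $|y'|\ge\rho_{j-1}$. If $k=1$, take $\lambda_j=1$. With $S_j(x,y)=(a_j+r_jx,r_jy)$, define
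$$\varphi_j(x,y)=\begin{cases}S_j\Phi_{\lambda_j(y')}S_j^{-1}(x,y),&|y_1|\le t_j,\\(x,y),&|y_1|>t_j.\end{cases}$$

By Proposition 8, $\varphi_j$ is a smooth diffeomorphism that preserves $y'$ and preserves volume. Scaling $\lambda_j$ down to $0$ gives a smooth isotopy to the identity. By periodicity and the bound on $\nabla\lambda_j$, there is a constant $M\ge1$, independent of $j$, such that
$$\|D(\varphi_j^{\pm1})\|\le M,\qquad|\varphi_j-\mathrm{id}|\le Mr_j.$$

The open set $\Omega_j$ of points moved by $\varphi_j$ satisfies
$$\Omega_j\subset U_j\times\{\|y\|<\rho_{j-1}\},\qquad\Omega_j\cap\{\|y\|\le\rho_j\}\subset E_j\times\mathbb R^k.$$
For $i<j$ we have $\rho_{j-1}\le\rho_i$ and $U_j\cap E_i=\emptyset$. So the sets $\Omega_j$ are pairwise disjoint.

It follows that the diffeomorphisms $f_J=\varphi_J\circ\dots\circ\varphi_1$ satisfy $\|D(f_J^{\pm1})\|\le M$, and hence are $M$-bi-Lipschitz. They are the identity outside the ball $\mathbb B=B(0,3)\subset\mathbb R^n$. They converge uniformly to a map $f_\infty$, which equals $\varphi_j$ on each $\Omega_j$ and is the identity elsewhere.

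### The blow-up

**Proposition 10.** *For no $m$ does $f_\infty$ have an $m$-chain on $\mathbb B$.*

*Proof.* Suppose that $F_0,\dots,F_m$ is such a chain, and consider the Lipschitz map $F=(F_0,\dots,F_m)$. Let $Y$ be the unit ball of $\mathbb R^k$. For every $x\in B(0,1)$, the derivative
$$G_x=D_yF(x,\cdot)$$
exists almost everywhere on $Y$ and is bounded independently of $x$. The map $x\mapsto G_x$ is weakly continuous into $L^2(Y)$, because $F(x,\cdot)$ depends continuously on $x$ in the uniform norm.

*Claim.* For every integer $q\ge1$ there are $j\ge q$, $v\in\frac12Y$, and a linear map $A$, bounded independently of $q$, such that
$$\sum_{l=1}^q\int_{|y|<q}\big|G_{a_j+r_jc_l}(v+r_jy)-A\big|^2\,dy<\frac1q.\tag{5}$$

To prove this, let $\delta>0$ and choose $d\in C$ with
$$\|G_d\|_2^2>\sup_{x\in C}\|G_x\|_2^2-\delta.$$
For $x\in C$ close enough to $d$, weak continuity gives
$$\|G_x-G_d\|_2^2=\|G_x\|_2^2-\|G_d\|_2^2-2\langle G_x-G_d,G_d\rangle<2\delta.$$
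If $j$ is large and $d_j=d$, this applies to all the points $x=a_j+r_jc_l$ with $l\le q$.

Take $A=G_d(v)$ and integrate the left side of (5) over $v\in\frac12Y$. The result is at most
$$2q\int_{|y|<q}\Big(2\delta+\big\|G_d(\cdot+r_jy)-G_d\big\|^2_{L^2(Y/2)}\Big)\,dy.$$
Translation is continuous in $L^2$. So this quantity is arbitrarily small if we first choose $\delta$ small and then choose $j$ large with $d_j=d$. Some $v$ then satisfies (5), which proves the claim.

With $j,v,A$ depending on $q$ as in the claim, consider the maps
$$(x,y)\mapsto\frac{F(a_j+r_jx,\ v+r_jy)-F(a_j,v)}{r_j},\qquad|x|<j,\quad|y|<\frac1{2r_j}.$$
Along a subsequence, as $q\to\infty$, they converge locally uniformly on $\mathbb R^n$ to a map $H=(H_0,\dots,H_m)$. We may also assume that the linear maps $A$ converge to some $A_\infty$, and that $v/r_j$ converges modulo $3\mathbb Z^k$ to some $y_0$.

We have $H_0=\mathrm{id}$, and each $H_iH_{i-1}^{-1}$ is $\eta$-quasisymmetric and $m$-bi-Lipschitz. Each $H_i$ is thus a bi-Lipschitz embedding of $\mathbb R^n$ into itself, and it is onto by invariance of domain.

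By (5),
$$H(x,y)=H(x,0)+A_\infty y$$
for every $x=c_l$ and every $y$. By continuity this holds for all $x\notin E$, and in particular for $x\in Z$. So every $H_i$ is straight.

It remains to identify $H_m$. On $U_j\times Y$, the maps $\varphi_i$ with $i<j$ are the identity, and $\varphi_j=S_j\Phi S_j^{-1}$. The maps $\varphi_i$ with $i>j$ move points by at most $Mr_{j+1}$. Hence
$$|f_\infty-S_j\Phi S_j^{-1}|\le Mr_{j+1}=o(r_j)\qquad\text{on }U_j\times Y.$$
By the periodicity of $\Phi$, it follows that $H_m(x,y)=\Phi(x,y+y_0)+\text{const}$.

Replace each $H_i(x,y)$ by $H_i(x,y-y_0)$ plus a suitable constant. The maps remain straight, the factors remain $\eta$-quasisymmetric, and now $H_0=\mathrm{id}$ and $H_m=\Phi$. This contradicts Proposition 9. ∎

## 7. Proofs of the main results

Fix $m$, and suppose that every $f_J$ has an $m$-chain on $\mathbb B$. Translate the intermediate maps so that they fix $0$. Arzelà–Ascoli then gives an $m$-chain for $f_\infty$, contrary to Proposition 10. So some $f_J$ has no $m$-chain on $\mathbb B$. After rescaling we obtain the following.

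> (∗) For every $m$ there is a volume-preserving $M$-bi-Lipschitz $C^\infty$ diffeomorphism $\hat f_m$ of $\mathbb R^n$, supported in the unit ball and smoothly isotopic to the identity, that has no $m$-chain on the unit ball. The constant $M$ depends only on $n$ and $\eta$.

**Proof of Theorem 2.** Take $\eta(t)=L^2t$. We may assume that $m\ge L$. A composition of at most $m$ embeddings that are $L$-bi-Lipschitz then gives an $m$-chain, so (∗) applies. ∎

**Proof of Theorem 1.** Choose $\eta$ so that every $K$-quasiconformal embedding is $\eta$-quasisymmetric near each point. Fix a unit vector $z_0\in\mathbb R^n$. The balls $B_m=B(2^{-m}z_0,8^{-m})$, $m\ge1$, have disjoint closures and accumulate only at $0$. Let $f$ be a rescaled copy of $\hat f_m$ on each $B_m$, and the identity elsewhere.

Then $f$ is a volume-preserving homeomorphism. It is a smooth diffeomorphism away from $0$, with $\|D(f^{\pm1})\|\le M$ there, so it is $M$-bi-Lipschitz. Also $|f(z)-z|\le16|z|^3$, so $Df(0)=I$. This proves (a).

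Suppose that near $0$ the map $f$ is a finite composition of bi-Lipschitz $K$-quasiconformal embeddings. On a smaller neighbourhood $U$, all the factors are $\eta$-quasisymmetric. So $f$ has an $m$-chain on $U$ for all large $m$. But $B_m\subset U$ for large $m$, which contradicts (∗). This proves (b). ∎

**Proof of Corollary 3.** Every point of $\mathcal M$ has a smooth $2$-bi-Lipschitz chart. Take $f$ from Theorem 1 with $K=(4L)^{2n}$. Transplant a small rescaled copy of $f$ through such a chart, and extend it by the identity. The result is a bi-Lipschitz homeomorphism of $\mathcal M$.

Suppose that it is a composition of $L$-bi-Lipschitz homeomorphisms. Read the factors in $2$-bi-Lipschitz charts at the successive images of the singular point, using the original chart at both ends. This expresses $f$ near $0$ as a composition of $4L$-bi-Lipschitz embeddings, contrary to Theorem 1.

For $S\subset\mathbb N$, let $f^S$ equal $f$ on the balls $B_m$ with $m\in S$, and the identity elsewhere. If $S\triangle S'$ is infinite, then $f^S(f^{S'})^{-1}$ or its inverse agrees with $f$ on infinitely many $B_m$. By (∗) and the same argument, the transplants of $f^S$ and $f^{S'}$ lie in different cosets. There are $2^{\aleph_0}$ subsets of $\mathbb N$ modulo finite sets, which gives the bound on the index. ∎
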